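\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\II}{{\mathcal I}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\vphi}{{\varphi}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vt}{{\vartheta}}
\newcommand{\wt}[1]{{\widetilde{#1}}}
\newcommand{\wh}[1]{{\widehat{#1}}}
\newcommand{\Stop}{{\mathsf{Stop}}}
\newcommand{\Tree}{{\mathsf{Tree}}}
\newcommand{\Top}{{\mathsf{Top}}}
\newcommand{\LD}{{\mathsf{LD}}}
\newcommand{\HD}{{\mathsf{HD}}}
\newcommand{\BE}{{\mathsf{BE}}}
\newcommand{\BA}{{\mathsf{BA}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
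\newtheorem{propo}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $0<n<d$ be integers and let $\mu$ be a Radon measure in $\R^d$ with positive upper $n$-dimensional density $\mu$-a.e. We prove that $\mu$ is $n$-rectifiable if and only if
$$\int_0^1 \left|\frac{\mu(B(x,r))}{r^n} - \frac{\mu(B(x,2r))}{(2r)^n}\right|^2\,\frac{dr}r< \infty
\quad\mbox{for $\mu$-a.e.\ $x$.}$$
This answers a question of Tolsa and Toro, previously settled for $n=1$ by Tolsa. We also obtain a two-sided geometric estimate for the $L^2(\mu)$ norm of the square function, valid for all compactly supported measures. As a consequence, this square function characterizes the measures in $\R^{n+1}$ with $L^2$-bounded Riesz transform.
\end{abstract}

\title{Rectifiability via a square function without lower density bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

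\maketitle

\section{Introduction}

Fix integers $0<n<d$. A subset of $\R^d$ is $n$-rectifiable if countably many Lipschitz images of $\R^n$ cover it up to a set of zero $n$-dimensional Hausdorff measure $\HH^n$. A Radon measure is $n$-rectifiable if it is absolutely continuous with respect to the restriction of $\HH^n$ to such a set.

For a Radon measure $\mu$ in $\R^d$ put
$$\Theta_\mu(x,r)=\frac{\mu(B(x,r))}{r^n},\qquad \Delta_\mu(x,r)=\Theta_\mu(x,r)-\Theta_\mu(x,2r).$$
The upper limit, the lower limit and the limit of $\Theta_\mu(x,r)$ as $r\to0$ are denoted by $\Theta^{n,*}(x,\mu)$, $\Theta^n_*(x,\mu)$ and $\Theta^n(x,\mu)$. By Preiss' theorem \cite{Pr}, the $n$-rectifiable measures are exactly those for which $\Theta^n(x,\mu)$ exists and is positive and finite $\mu$-a.e.

Chousionis, Garnett, Le and Tolsa \cite{CGLT} showed that an AD-regular measure is uniformly rectifiable precisely when $\Delta_\mu^2$ satisfies a Carleson estimate. Tolsa and Toro \cite{TT} then found the pointwise counterpart: if $0<\Theta^n_*(x,\mu)\leq\Theta^{n,*}(x,\mu)<\infty$ $\mu$-a.e., then $n$-rectifiability is equivalent to the $\mu$-a.e.\ validity of
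\begin{equation}\label{eqsq}
\int_0^1\Delta_\mu(x,r)^2\,\frac{dr}r<\infty.
\end{equation}
They asked whether positive upper density would suffice in place of positive lower density. The difference matters, because a set of finite $\HH^n$ measure has positive upper density almost everywhere, whereas its lower density may vanish. Tolsa \cite{To2} gave an affirmative answer for $n=1$ and left open the case $n>1$. As far as we know it has remained open; the recent variants in \cite{Le} keep both density assumptions of \cite{TT}. Our main result covers all dimensions.

\begin{theorem}\label{teomain}
For a Radon measure $\mu$ in $\R^d$, the following are equivalent:
\begin{itemize}
\item[(a)] $\mu$ is $n$-rectifiable.
\item[(b)] For $\mu$-a.e.\ $x$, $\Theta^{n,*}(x,\mu)>0$ and \eqref{eqsq} holds.
\end{itemize}
Moreover, for every Radon measure $\mu$, the density $\Theta^n(x,\mu)$ exists and is finite at $\mu$-almost every point where \eqref{eqsq} holds.
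\end{theorem}

For sets, no density hypothesis remains, by \cite[Theorem 6.2]{Ma}.

\begin{coro}
A Borel set $E\subset\R^d$ with $\HH^n(E)<\infty$ is $n$-rectifiable if and only if
$$\int_0^1 \left|\frac{\HH^n(B(x,r)\cap E)}{r^n} - \frac{\HH^n(B(x,2r)\cap E)}{(2r)^n}\right|^2\frac{dr}r< \infty
\quad\mbox{for $\HH^n$-a.e.\ $x\in E$.}$$
\end{coro}

The proof is quantitative. Consider the coefficients of Jones, David and Semmes,
$$\beta_\mu(x,r)^2=\inf_L\frac1{r^n}\int_{B(x,r)}\left(\frac{\dist(y,L)}r\right)^2d\mu(y),$$
where $L$ ranges over the affine $n$-planes. Set $M\mu(x)=\sup_{r>0}\Theta_\mu(x,r)$ and
$$T\mu(x)=\left(\int_0^\infty\Delta_\mu(x,r)^2\,\frac{dr}r\right)^{1/2},\qquad
W\mu(x)=\int_0^\infty\beta_\mu(x,r)^2\,\Theta_\mu(x,r)\,\frac{dr}r.$$

\begin{theorem}\label{teol2}
For every compactly supported Radon measure $\mu$ in $\R^d$,
$$\int (T\mu)^2\,d\mu\approx\int (M\mu)^2\,d\mu+\int W\mu\,d\mu,$$
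with constants depending only on $n$ and $d$.
\end{theorem}

Together with results from \cite{Gi}, \cite{JNT} and \cite{DT}, this extends to higher dimensions the second main theorem of \cite{To2}, which concerns the Cauchy transform.

\begin{coro}\label{corosio}
For a Radon measure $\mu$ in $\R^d$ without atoms, the following are equivalent:
\begin{itemize}
\item[(i)] There is $C$ such that $\int_Q T(\mu|_Q)^2\,d\mu\leq C\mu(Q)$ for every Euclidean cube $Q$.
\item[(ii)] All $n$-dimensional Calder\'on-Zygmund operators with smooth odd convolution kernel are bounded in $L^2(\mu)$.
\end{itemize}
If $d=n+1$, they are also equivalent to the $L^2(\mu)$ boundedness of the $n$-dimensional Riesz transform.
\end{coro}

Neither condition in Theorem \ref{teomain}(b) can be dropped, and the exponent $2$ is optimal. Indeed, Lebesgue measure in $\R^d$ satisfies \eqref{eqsq}. On the other hand, Shapiro \cite{Sh} constructed a singular measure $\lambda$ on the line with $|\lambda(I)-\lambda(I')|\lesssim |I|\,|\log|I||^{-1/2}$ for short adjacent intervals of equal length. Its product $\mu$ with Lebesgue measure in $\R^{n-1}$ has infinite density $\mu$-a.e., so it is not $n$-rectifiable. However, $|\Delta_\mu(x,r)|\lesssim|\log r|^{-1/2}$ for $x\in\R^n$ and small $r$, and so \eqref{eqsq} holds with any exponent $p>2$ in place of $2$.

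The difficulty in Theorem \ref{teomain} is that \eqref{eqsq} controls the increments of the density only in $\ell^2$. This seems to allow the density to drift between $0$ and $1$ infinitely often. In \cite{To2} such oscillations are controlled by means of measures on approximating curves. We use a different mechanism. Near a Lipschitz graph with small slope, the density at scale $2^{-k}$ is a supermartingale divided by a submartingale, up to a square summable error. Such a quotient cannot increase much if its quadratic variation is small. The error is not small, but it becomes so when we keep only one scale out of every $q$, with $q$ large. This is the content of Proposition \ref{propograph}.

The framework around that proposition comes from earlier work. The compactness argument in Section \ref{secgood} is modeled on \cite{CGLT} and \cite{To2}, and the propagation of flatness to smaller scales on \cite{PTT} and \cite{To1}. The stopping time construction of Lipschitz graphs goes back to \cite{DS} and \cite{Leg}, and we pack cubes according to their squared density as in \cite{To2} and \cite{AT}. The implication (a)$\Rightarrow$(b) is due to Tolsa and Toro \cite{TT}. The upper bound for $T\mu$ in Theorem \ref{teol2} relies on the corona decomposition of Azzam and Tolsa \cite{AT}, which is not needed for Theorem \ref{teomain}.

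We write $a\lesssim b$ if $a\leq Cb$, and $a\approx b$ if $a\lesssim b\lesssim a$. Unless otherwise stated, constants depend only on $n$ and $d$. Balls are open, $B_n(u,r)$ is a ball of $\R^n$, and $\omega_n$ is the volume of $B_n(0,1)$. On $n$-planes, $\HH^n$ is Lebesgue measure. If $B=B(x,r)$, we also write $\Theta_\mu(B)$ and $\beta_\mu(B)$.

\section{Preliminaries}

\subsection{Two kernels}

For a function $\Psi$ on $\R^d$ let $\Psi_r(x)=r^{-n}\Psi(x/r)$. Define
$$\vphi(x)=\frac1{\omega_n\log2}\int_{1/2}^1\frac{\chi_{B(0,t)}(x)}{t^n}\,\frac{dt}t,\qquad
\psi(x)=\left(\frac{\chi_{B(0,t)}(x)}{t^n}-\frac{\chi_{B(0,2t)}(x)}{(2t)^n}\right)_{1/4\leq t\leq1/2}.$$
Both vanish outside $B(0,1)$. The function $\vphi$ is Lipschitz, is constant on $B(0,1/2)$, and has integral $1$ on each $n$-plane through the origin. We regard $\psi$ as a function with values in the Hilbert space $L^2([\frac14,\frac12],\frac{dt}t)$, and then it is H\"older continuous with exponent $1/2$. Since $\omega_n\,\vphi_r*\mu(x)$ is the mean of $\Theta_\mu(x,t)$ over $[r/2,r]$ with respect to $dt/t$, we have
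\begin{equation}\label{eqker}
|\vphi_{r/2}*\mu(x)-\vphi_r*\mu(x)|^2\lesssim\int_{r/4}^{r/2}\Delta_\mu(x,t)^2\,\frac{dt}t=|\psi_r*\mu(x)|^2.
\end{equation}

\subsection{Uniform measures}

A non-zero measure $\nu$ is $n$-uniform if $\nu(B(x,r))=c\,r^n$ for some $c$, all $x\in\supp\nu$ and all $r>0$. We call it normalized if $c=\omega_n$. We need three known facts.

\begin{itemize}
\item[(U1)] An $n$-uniform measure $\nu$ is $n$-rectifiable \cite{Pr}. In particular, $\beta_\nu(x,r)\to0$ as $r\to0$ for $\nu$-a.e.\ $x$.
\item[(U2)] There is $\tau_0>0$ such that every normalized $n$-uniform measure with $\limsup_{r\to\infty}\beta_\nu(0,r)\leq\tau_0$ equals $\HH^n|_L$ for some $n$-plane $L$.
\item[(U3)] A non-zero Radon measure $\nu$ with $\Delta_\nu(x,r)=0$ for all $x\in\supp\nu$ and $r>0$ is $n$-uniform.
\end{itemize}

Statement (U2) is due to Preiss; see \cite[Theorem 2.4]{To1}. There it is phrased with the $L^\infty$ coefficient of the tangent measure at infinity. That measure is uniform, so its $L^\infty$ coefficients are small when its $L^2$ coefficients are. Statement (U3) follows from \cite[Theorem 3.10]{CGLT}, which assumes that $\nu$ is AD-regular and that a Gaussian average of $\Delta_\nu(x,\cdot)$ vanishes. The AD-regularity is automatic: given $x_0\in\supp\nu$, for large $k$ we have $\Theta_\nu(x,r)=\Theta_\nu(x,2^kr)\approx\Theta_\nu(x_0,1)$.

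\subsection{Dyadic cubes}

Let $\mu\neq0$ have compact support. We use the lattice $\DD=\bigcup_{k\geq k_0}\DD_k$ of David and Mattila \cite[Theorem 3.2 and Lemma 5.31]{DM}, in the form given in \cite{AT}. Here $k_0$ is any integer such that $A_0^{-k_0}$ exceeds the diameter of $\supp\mu$, and $A_0\gg C_0\gg1$ are constants depending only on $n,d$. The families $\DD_k$ are nested partitions of $\supp\mu$ into Borel sets, called cubes. Cubes of different generations are regarded as different even if they coincide as sets. Each $Q\in\DD_k$ has a ball $B(Q)=B(z_Q,r(Q))$ such that
$$z_Q\in\supp\mu,\qquad A_0^{-k}\leq r(Q)\leq C_0A_0^{-k},\qquad B(Q)\cap\supp\mu\subset Q\subset 28B(Q),$$
and the balls $5B(Q)$, $Q\in\DD_k$, are disjoint. We set
$$\ell(Q)=100\,C_0A_0^{-k},\qquad B_Q=B(z_Q,\ell(Q)),\qquad D(Q)=\frac{\mu(100B(Q))}{\ell(Q)^n}.$$
The cube $Q$ is \emph{doubling} if $\mu(100B(Q))\leq C_0\,\mu(B(Q))$. The only cube $R_0$ of $\DD_{k_0}$ is doubling. If $P$ lies $j\geq1$ generations below $Q$ and no cube strictly between them is doubling, then $\mu(100B(P))\leq A_0^{-10n(j-1)}\mu(100B(Q))$, and therefore
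\begin{equation}\label{eqdecay}
D(P)\lesssim\frac{\ell(P)}{\ell(Q)}\,D(Q).
\end{equation}
The smallest doubling cube containing $Q$ is denoted by $\wh Q$. The maximal doubling cubes strictly contained in a doubling cube are its \emph{successors}.

We will have to detect small changes of density. So, for a doubling cube $Q$, we define
$$\theta(Q)=\frac1{\mu(Q)}\int_Q\vphi_{4r(Q)}*\mu\,d\mu.$$
The integrand is $\lesssim D(Q)$ on $Q$ and $\gtrsim D(Q)$ on $B(Q)$. Hence $\theta(Q)\approx D(Q)\approx\mu(Q)/\ell(Q)^n$.

\section{The density cannot increase along a Lipschitz graph if the square function is small}\label{secgraph}

In this section we are given $C_1$-Lipschitz maps $g:\R^n\to\R^d$, $\pi:\R^d\to\R^n$ and $\rho:\R^d\to(0,\infty)$, with $\pi\circ g={\rm Id}$, and a compactly supported measure $\nu$. We assume that, for all $y\in\R^d$,
\begin{equation}\label{eqset}
\|\nu\|\leq C_1,\qquad |y-g(\pi y)|\leq C_1\rho(y),\qquad \nu(B(y,r))\leq C_1r^n\quad\mbox{if $r\geq\rho(y)$.}
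\end{equation}
Implicit constants may depend on $C_1$. Let $\sigma$ be the image of Lebesgue measure under $g$. For $k\geq0$, let $r_k=2^{-k}$, let $\II_k$ be the family of cubes with side length $r_k$ in the dyadic grid of $\R^n$ that contains $I_0=[-\frac12,\frac12)^n$, and let $\EE_k$ be the conditional expectation with respect to $\II_k$.

For a $(d-n)\times n$ matrix $X$ with Euclidean norm $|X|$, put
$$J(X)=\det({\rm Id}+X^TX)^{1/2}=1+\tfrac12|X|^2+O(|X|^4).$$
This function is smooth, so we can fix $\eta_0\in(0,\frac1{10})$ such that on $\{|X|\leq\eta_0\}$ it is convex and satisfies $J(X)\geq1+\frac14|X|^2$. Our goal is the next estimate.

\begin{propo}\label{propograph}
Suppose that $g(u)=(u,A(u))$, where $A:\R^n\to\R^{d-n}$ satisfies $|\nabla A|\leq\eta_0$. Let $q\geq1$ be an integer and let $m:I_0\to\{0,1,\ldots\}$ be a bounded stopping time for $\{\II_k\}$ such that $\rho(g(u))\leq 2^{-m(u)-q}$ on $I_0$. Put
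$$\vt_k(u)=\vphi_{r_k}*\nu(g(u)),\qquad S(u)^2=\sum_{0\leq k<m(u)+q}|\vt_{k+1}(u)-\vt_k(u)|^2.$$
Then
$$\int_{I_0}\max_{0\leq k\leq m(u)}\bigl(\vt_k(u)-\vt_0(u)\bigr)\,du\lesssim q^{-1/2}+q^{1/2}\|S\|_{L^2(I_0)}.$$
\end{propo}

By \eqref{eqset}, the set $\{y:|\pi y-u|\leq r,\ \rho(y)\leq r\}$ has diameter $\lesssim r$, and so
\begin{equation}\label{eqbox}
\nu\bigl(\{y:|\pi y-u|\leq r,\ \rho(y)\leq r\}\bigr)\lesssim r^n\quad\mbox{for all $u\in\R^n$, $r>0$.}
\end{equation}
Let $\nu_k$ be the image of $\nu|_{\{\rho\leq r_k\}}$ under $\pi$, and set
$$f_k=\sum_{I\in\II_k}\frac{\nu_k(I)}{|I|}\,\chi_I,\qquad b_k=f_{k+1}-f_k.$$
Then $0\leq f_k\lesssim1$ by \eqref{eqbox}. Since $\nu_{k+1}\leq\nu_k$, we have $\EE_kb_k\leq0$, that is, $f_k$ is a supermartingale. Further,
$$\|b_k\|_2^2=\|f_{k+1}\|_2^2-\|f_k\|_2^2-2\int f_k\,\EE_kb_k
\leq\|f_{k+1}\|_2^2-\|f_k\|_2^2+C\bigl(\|\nu_k\|-\|\nu_{k+1}\|\bigr).$$
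Summing, we get
\begin{equation}\label{eqbk}
\|f_0\|_2^2+\sum_{k\geq0}\|b_k\|_2^2\lesssim1.
\end{equation}

The first lemma is a version for measures of a familiar step in $T(b)$ theorems for square functions; compare \cite{Se}. It does not require $g(\R^n)$ to be a graph.

\begin{lemma}\label{lemcomp}
For $\Psi=\vphi$ and for $\Psi=\psi$,
$$\sum_{k\geq0}\int_{\{\rho\circ g\leq r_k\}}\bigl|\Psi_{r_k}*\nu(g(u))-f_k(u)\,\Psi_{r_k}*\sigma(g(u))\bigr|^2\,du\lesssim1.$$
\end{lemma}

\begin{proof}
Let $H_k(u,v)=\Psi_{r_k}(g(u)-g(v))$, which vanishes unless $|u-v|\leq C_1r_k$. The difference in the statement is the sum of
\begin{align*}
F_k^1(u)&=\int\bigl[\Psi_{r_k}(g(u)-y)-\chi_{\{\rho\leq r_k\}}(y)\,H_k(u,\pi y)\bigr]\,d\nu(y),\\
F_k^2(u)&=\int H_k(u,v)\,\bigl(d\nu_k(v)-f_k(v)\,dv\bigr),\\
F_k^3(u)&=\int H_k(u,v)\,\bigl(f_k(v)-f_k(u)\bigr)\,dv.
\end{align*}

Suppose that $\rho(g(u))\leq r_k$. The integrand in $F^1_k(u)$ vanishes unless $|\pi y-u|\lesssim r_k$ and $\rho(y)\lesssim r_k$, and its norm is $\lesssim r_k^{-n}(\rho(y)/r_k)^{1/2}$. Thus $|F_k^1(u)|\lesssim1$ by \eqref{eqbox}, and Fubini gives
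$$\sum_k\int_{\{\rho\circ g\leq r_k\}}|F_k^1|^2\lesssim\sum_k\int_{\{\rho\circ g\leq r_k\}}|F_k^1|
\lesssim\int\sum_{k:\,r_k\gtrsim\rho(y)}\Bigl(\frac{\rho(y)}{r_k}\Bigr)^{1/2}d\nu(y)\lesssim1.$$

Since $\nu_j=0$ for large $j$, we can write $\nu_k-f_k\,dv=\sum_{j\geq k}\lambda_j$, where $\lambda_j=(\nu_j-\nu_{j+1})+b_j\,dv$. Each $I\in\II_j$ has $\lambda_j(I)=0$. As $\nu_j-\nu_{j+1}\geq0$, this implies $|\lambda_j|(I)\leq2\int_I|b_j|$. The oscillation of $H_k(u,\cdot)$ on $I$ is $\lesssim r_k^{-n}2^{(k-j)/2}$. Hence
$$|F_k^2|\lesssim\sum_{j\geq k}2^{(k-j)/2}\,\mathcal Mb_j,$$
where $\mathcal M$ is the Hardy-Littlewood maximal operator. By \eqref{eqbk}, $\sum_k\|F_k^2\|_2^2\lesssim1$.

Finally, let $\osc_kF(u)=\sup_{|v-u|\leq C_1r_k}|F(v)-F(u)|$. If $j\leq k$ and $F$ is constant on the cubes of $\II_j$, then $\osc_kF$ vanishes at distance greater than $C_1r_k$ from their boundaries, and so $\|\osc_kF\|_2\lesssim2^{(j-k)/2}\|F\|_2$. Writing $f_k=f_0+\sum_{j<k}b_j$, we obtain
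$$\|F_k^3\|_2\lesssim\|\osc_kf_k\|_2\lesssim2^{-k/2}\|f_0\|_2+\sum_{j<k}2^{(j-k)/2}\|b_j\|_2.$$
Using \eqref{eqbk} once more finishes the proof.
\end{proof}

\begin{lemma}\label{lemjac}
Let $g$ and $A$ be as in Proposition \ref{propograph}, and let $X_k=\EE_k\nabla A$. Then
$$\sum_{k\geq0}\int_{I_0}\left|\vphi_{r_k}*\sigma(g(u))-\frac1{J(X_k(u))}\right|^2du\lesssim1.$$
\end{lemma}

\begin{proof}
By the area formula, $\int\vphi_{r}(w,Xw)\,dw=1/J(X)$. Since $\vphi$ is Lipschitz, the integrand in the statement is at most
$$\frac C{r_k^{n+2}}\int_{|w|\leq r_k}|A(u+w)-A(u)-X_k(u)w|^2\,dw.$$
To estimate this quantity we may subtract a constant from $A$ and multiply by a cutoff, so that $\|\nabla A\|_{L^2(\R^n)}\lesssim1$. Let $\phi$ be the restriction of $\vphi$ to $\R^n$ and let $P_kF=\phi_{r_k}*F$. The classical inequality $\sum_k\|P_kF-\EE_kF\|_2^2\lesssim\|F\|_2^2$, which follows from the arguments used for $F^2_k$ and $F^3_k$ above, allows us to replace $X_k$ by $P_k\nabla A$. The lemma then follows from Plancherel's theorem, because for $|w|\leq r_k$
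$$r_k^{-1}\bigl|e^{iw\cdot\zeta}-1-i(w\cdot\zeta)\,\wh\phi(r_k\zeta)\bigr|\lesssim|\zeta|\,\min\bigl(r_k|\zeta|,\,(r_k|\zeta|)^{-1}\bigr),$$
and the squares of the right sides add up to at most $C|\zeta|^2$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{propograph}]
All norms are taken on $I_0$. Put $J_k=J(X_k)\geq1$ and $Z_k=f_k/J_k$. By Jensen's inequality, $J_k$ is a submartingale. By the two preceding lemmas, $\vt_k=Z_k+\xi_k$ with $\int_{I_0}\sum_{k\leq m+q}\xi_k^2\lesssim1$. So there is $i\in\{0,\ldots,q-1\}$ such that, setting $k_j=i+jq$ for $j\geq0$,
$$\xi:=\Bigl(\sum_{j:\,k_j\leq m+q}\xi_{k_j}^2\Bigr)^{1/2}\quad\mbox{satisfies}\quad\|\xi\|_2\lesssim q^{-1/2}.$$
Let $Y_j=\chi_{\{k_j<m\}}(Z_{k_{j+1}}-Z_{k_j})$ and $\gamma=q^{-1/2}+q^{1/2}\|S\|_2$. By Cauchy-Schwarz, $\sum_jY_j^2\lesssim\xi^2+qS^2$, and thus $\sum_j\|Y_j\|_2^2\lesssim\gamma^2$.

For $k<l$ we have
$$\EE_k\bigl[(Z_l-Z_k)J_l\bigr]=\EE_kf_l-Z_k\,\EE_kJ_l\leq f_k-Z_kJ_k=0.$$
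The set $\{k_j<m\}$ is a union of cubes from $\II_{k_j}$. Hence $\EE_{k_j}[Y_jJ_{k_{j+1}}]\leq0$, and therefore
$$\EE_{k_j}Y_j\leq\EE_{k_j}\bigl[\,|Y_j|\,|J_{k_{j+1}}-J_{k_j}|\,\bigr].$$
By orthogonality, $\sum_j\|J_{k_{j+1}}-J_{k_j}\|_2^2\lesssim\sum_j\|X_{k_{j+1}}-X_{k_j}\|_2^2\lesssim1$. It follows that $\sum_j\|(\EE_{k_j}Y_j)_+\|_1\lesssim\gamma$. We combine this with Doob's inequality for the martingale with differences $Y_j-\EE_{k_j}Y_j$, and get
$$\int_{I_0}\max_{l\geq0}\sum_{j<l}Y_j\,du\lesssim\gamma.$$

Given $u\in I_0$ and $k\leq m(u)$, let $l$ be the least index with $k_l\geq k$. At the point $u$,
$$\vt_k-\vt_0=(\vt_k-\vt_{k_l})+(\xi_{k_l}-\xi_{i})+\sum_{j<l}Y_j+(\vt_{i}-\vt_0)
\leq2q^{1/2}S+2\xi+\sum_{j<l}Y_j.$$
Taking the maximum over $k$ and integrating proves the proposition.
\end{proof}

We will pass from Lebesgue measure back to $\nu$ by means of the following form of Carleson's embedding. It holds for any $g$ as in \eqref{eqset}.

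\begin{lemma}\label{lemtrans}
Let $F$ and $G$ be non-negative Borel functions on $\R^n$ and $\R^d$, respectively, such that $G(y)\leq F(u)$ whenever $|u-\pi y|<\rho(y)$. Then $\int G\,d\nu\lesssim\int F\,du$.
\end{lemma}

\begin{proof}
For $t>0$, the balls $B_n(\pi y,\rho(y))$ with $y\in\supp\nu$ and $G(y)>t$ lie in $\{F>t\}$. Choose a disjoint subfamily, given by points $y_i$, such that each ball meets a chosen one of at least half its radius. By \eqref{eqset}, the balls $B(y_i,C\rho(y_i))$ cover $\supp\nu\cap\{G>t\}$. Thus $\nu(\{G>t\})\lesssim\sum_i\rho(y_i)^n\lesssim|\{F>t\}|$. Now integrate in $t$.
\end{proof}

\section{Cubes where the square function is small}\label{secgood}

From now on we fix a compactly supported measure $\mu\neq0$, its lattice $\DD$, and a Borel set $E\subset\R^d$. The square function will be evaluated only at points of $E$. We also need a small parameter $\delta>0$ and a large integer $N$. Let
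$$E'=\{x\in E:\ \mu(B(x,r)\setminus E)\leq\delta\,\mu(B(x,r))\mbox{ for all }r>0\}.$$
The centered maximal operator associated with $\mu$ is of weak type $(1,1)$, so
\begin{equation}\label{eqE}
\mu(\R^d\setminus E')\lesssim\delta^{-1}\mu(\R^d\setminus E).
\end{equation}
For a doubling cube $Q$, let $L_Q$ be an $n$-plane that minimizes $\beta_\mu(B_Q)$, and define
$$e(Q)=\frac1{\mu(Q)}\int_{E\cap\delta^{-1}B_Q}\int_{\delta\ell(Q)}^{\delta^{-1}\ell(Q)}\Delta_\mu(x,r)^2\,\frac{dr}r\,d\mu(x).$$
We say that the doubling cube $Q$ is
\begin{itemize}
\item \emph{terminal} if $\mu(Q\cap E')<\frac12\mu(Q)$;
\item \emph{good} if it is not terminal and $e(Q)\leq4\delta\,\theta(Q)^2$;
\item \emph{flat} if it has at least $N$ ancestors in $\DD$, and $\beta_\mu(B_S)^2\leq\ve_0\,\Theta_\mu(B_S)$ whenever $S$ is $Q$ or one of its first $N$ ancestors.
\end{itemize}
The constant $\ve_0=\ve_0(n,d)$ is chosen in the next proof. These notions are unaffected by translations, dilations, and multiplication of $\mu$ by a constant, if the cubes are transformed accordingly.

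\begin{lemma}\label{lemcpt}
Let $Q_i$ be good cubes for some data $(\mu_i,E_i,\delta_i,N_i)$ with $\delta_i\to0$, rescaled so that $z_{Q_i}=0$ and $\ell(Q_i)=\theta(Q_i)=1$. Along a subsequence, $\mu_i$ converges weakly to a normalized $n$-uniform measure $\nu$ whose support meets $B(0,\frac13)$, and $\mu_i|_{\R^d\setminus E_i}$ converges weakly to $0$. If in addition the $Q_i$ are flat and $N_i\to\infty$, then $\nu=\HH^n|_L$ for some $n$-plane $L$, and $L_{Q_i}\to L$.
\end{lemma}

\begin{proof}
By Chebyshev's inequality, there is $x_i\in Q_i\cap E_i'$ with $\int_{\delta_i}^{1/\delta_i}\Delta_{\mu_i}(x_i,r)^2\frac{dr}r\leq8\delta_i$. We have $r(Q_i)\approx1$ and $\vphi_{r(Q_i)}*\mu_i(x_i)\lesssim1$. By \eqref{eqker}, for each fixed $k\geq0$ we get $\vphi_{2^kr(Q_i)}*\mu_i(x_i)\lesssim1$ when $i$ is large. So the $\mu_i$ are uniformly bounded on compact sets, and a subsequence converges to some $\nu$. Since $\mu_i(Q_i)\approx1$, the support of $\nu$ meets $B(0,\frac13)$. Since $x_i\in E_i'$, we have $\mu_i|_{\R^d\setminus E_i}\to0$.

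For each $r>0$, the continuous functions $\psi_r*\mu_i$ converge to $\psi_r*\nu$ locally uniformly. As $e(Q_i)\to0$, we deduce from \eqref{eqker} that $\psi_r*\nu=0$ on $\supp\nu$. By left continuity in $r$, $\Delta_\nu(x,r)=0$ for all $x\in\supp\nu$ and $r>0$. So $\nu$ is $n$-uniform by (U3), say with constant $c$. Then $\vphi_r*\nu=c/\omega_n$ on $\supp\nu$ for all $r$, and passing to the limit in the definition of $\theta(Q_i)$ gives $c=\omega_n$.

Suppose that the $Q_i$ are flat and $N_i\to\infty$. The $j$-th ancestor $S$ of $Q_i$ satisfies $B(0,\frac12A_0^j)\subset B_S\subset B(0,2A_0^j)$. Letting $i\to\infty$, we find that $\beta_\nu(0,\frac12A_0^j)^2\lesssim\ve_0$ for every $j\geq0$. Hence $\beta_\nu(0,r)^2\lesssim\ve_0$ for all $r\geq1$. We fix $\ve_0$ so small that (U2) applies, and then $\nu=\HH^n|_L$. In particular $\beta_{\mu_i}(0,1)\to0$. So the planes $L_{Q_i}$ stay at bounded distance from the origin, and any limit $L'$ of them satisfies $\int_{B(0,1)}\dist(y,L')^2\,d\nu=0$. This forces $L'=L$.
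\end{proof}

Below, $o(1)$ denotes a quantity that tends to $0$ as $\delta\to0$ and $N\to\infty$, uniformly in $\mu$, $E$ and the cubes involved, when all other parameters are fixed.

\begin{lemma}\label{lemflat}
Fix $K>1$ and $c>0$. If $\delta$ is small and $N$ is large enough, every good flat cube $Q$ satisfies $\dist(z_Q,L_Q)\leq\frac12\ell(Q)$ and the following.
\begin{itemize}
\item[(a)] If $f$ vanishes outside $KB_Q$ and is either $\ell(Q)^{-1}$-Lipschitz or the characteristic function of a ball, then
$$\left|\int f\,d\mu-\theta(Q)\int_{L_Q}f\,d\HH^n\right|+\mu(KB_Q\setminus E)\leq o(1)\,\theta(Q)\,\ell(Q)^n.$$
\item[(b)] If $P$ is good and flat, $K^{-1}\leq\ell(P)/\ell(Q)\leq K$ and $z_P\in KB_Q$, then the Hausdorff distance between $L_P\cap KB_Q$ and $L_Q\cap KB_Q$ is $o(1)\,\ell(Q)$.
\item[(c)] Every successor $P$ of $Q$ with $\theta(P)\geq c\,\theta(Q)$ is flat, and $\ell(P)\gtrsim c\,\ell(Q)$.
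\end{itemize}
\end{lemma}

\begin{proof}
The first assertion and the Lipschitz case of (a) follow from Lemma \ref{lemcpt} by contradiction. For balls, approximate from above and from below by Lipschitz functions. To get (b), apply (a) to both $P$ and $Q$ with a larger $K$ and compare the two measures $\theta(P)\HH^n|_{L_P}$ and $\theta(Q)\HH^n|_{L_Q}$.

In (c), the bound for $\ell(P)$ is \eqref{eqdecay}. Thus, if $P\subset S\subset Q$, then $\mu(B_S)\geq\mu(P)\gtrsim c^{n+1}\theta(Q)\ell(Q)^n$, and (a) gives $\beta_\mu(B_S)^2\leq o(1)\,\Theta_\mu(B_S)$. The remaining cubes among the first $N$ ancestors of $P$ are among the first $N$ ancestors of $Q$. So $P$ is flat.
\end{proof}

For $n\geq3$ there are uniform measures which are not supported on planes, and so a good cube need not be flat. The next lemma shows that flat cubes predominate a few generations further down.

\begin{lemma}\label{lemnonflat}
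There is $C_2=C_2(n,d)\geq1$ such that the following holds if $\delta$ is small enough in terms of $N$. For each good cube $R$ there is an integer $j\in[1,\delta^{-1}]$ such that the family $\mathcal S_j(R)$ of maximal doubling cubes lying at least $j$ generations below $R$ satisfies
$$\sum_{P\in\mathcal S_j(R):\,P\text{ not flat}}\theta(P)^2\mu(P)\leq\tfrac14\,\theta(R)^2\mu(R).$$
Moreover, $\theta(P)\leq C_2\theta(R)$ for every doubling cube $P\subset R$ that belongs to $\mathcal S_j(R)$ or lies fewer than $j$ generations below $R$.
\end{lemma}

\begin{proof}
Fix $N$. Arguing by contradiction, it suffices to take good cubes $R_i$ with $\mu_i\to\nu$ as in Lemma \ref{lemcpt}, and to find one $j$ which works for all large $i$.

Any ball of radius $r$ has $\nu$-measure at most $\omega_n(2r)^n$. So, for fixed $j$ and large $i$, we have $D(Q)\lesssim1$ for the cubes $Q$ at most $j$ generations below $R_i$, with a constant independent of $j$. By \eqref{eqdecay}, a cube $P\in\mathcal S_j(R_i)$ lying $j+l$ generations below $R_i$ has $\theta(P)\lesssim A_0^{-l}$. This gives the last assertion. It also shows that, for some $l_0=l_0(n,d)$, the cubes with $l>l_0$ contribute at most $\frac18\mu_i(R_i)$ to the sum.

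Take $j>N$. Each of the remaining non-flat cubes is contained in a cube $S\subset R_i$ with $\beta_{\mu_i}(B_S)^2>\ve_0\Theta_{\mu_i}(B_S)$ and $\ell(S)=A_0^{-k}$, where $j-N\leq k\leq j+l_0$. For a given side length $t=A_0^{-k}$, the centers of these cubes $S$ are $ct$-separated, and
$$\limsup_{i\to\infty}\sum_S\mu_i(S)\leq\limsup_{i\to\infty}\frac{t^n}{\ve_0}\sum_S\beta_{\mu_i}(B_S)^2\lesssim\int_{B(0,4)}\beta_\nu(x,5t)^2\,d\nu(x).$$
To see the last inequality, pass to a subsequence along which the centers converge. If $z_S\to z$, then $\limsup\beta_{\mu_i}(B_S)\lesssim\beta_\nu(z,2t)\lesssim\beta_\nu(x,5t)$ for all $x\in B(z,3t)$, and $\nu(B(z,3t))\gtrsim t^n$ unless $\beta_\nu(z,2t)=0$. By (U1) and dominated convergence, the integral tends to $0$ with $t$. There are $N+l_0+1$ values of $k$, so for large $j$ these cubes also contribute at most $\frac18\mu_i(R_i)$.
\end{proof}

We set $\Lambda=4C_2^2$ and give each doubling cube the weight
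$$\Phi(Q)=\begin{cases}0&\mbox{if $Q$ is terminal,}\\ \theta(Q)^2\mu(Q)&\mbox{if $Q$ is flat and not terminal,}\\ \Lambda\,\theta(Q)^2\mu(Q)&\mbox{otherwise.}\end{cases}$$
If $R$ is good and not flat, then the family in Lemma \ref{lemnonflat} satisfies
\begin{equation}\label{eqnonflat}
\sum_{P\in\mathcal S_j(R)}\Phi(P)\leq\bigl(C_2^2+\tfrac14\Lambda\bigr)\theta(R)^2\mu(R)=\tfrac12\Phi(R).
\end{equation}

\section{The weight decreases below a flat cube}\label{sectree}

Here we prove a counterpart of \eqref{eqnonflat} for flat cubes. Let $R$ be flat and not terminal, with $e(R)\leq\delta\,\theta(R)^2$. Put $\eta=\eta_0/(4\sqrt d)$, and let $s\in(0,\frac1{10})$ be a constant to be chosen. Let $\Stop(R)$ be the family of maximal doubling cubes $P\subsetneq R$ that satisfy one of the conditions below. Each of them is assigned to the first class that applies.
\begin{itemize}
\item $P$ is terminal.
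\item $P\in\LD$ if $\theta(P)<(1-s)\,\theta(R)$.
\item $P\in\BE$ if $\sum e(Q)>\delta\,\theta(R)^2$, the sum being over the doubling cubes with $P\subset Q\subset R$.
\item $P\in\HD$ if $\theta(P)>(1+\frac s2)\,\theta(R)$.
\item $P\in\BA$ if the largest principal angle between $L_P$ and $L_R$ exceeds $\eta$.
\end{itemize}
Let $\Tree(R)$ be the family of doubling cubes in $R$ that are not contained in any cube of $\Stop(R)$. We write $\mu(\HD)$ for the measure of the union of the cubes from $\HD$, and similarly for the other classes.

\begin{lemma}\label{lemmain}
There is $s=s(n,d)$ such that the following holds for all sufficiently small $\delta$ and sufficiently large $N$.
\begin{itemize}
\item[(a)] $\displaystyle\sum_{P\in\Stop(R)}\Phi(P)\leq\Bigl(1-\frac s4\Bigr)\Phi(R)+\frac C\delta\sum_{Q\in\Tree(R)\cup\Stop(R)}e(Q)\,\mu(Q)$.
\item[(b)] The points that belong to infinitely many cubes of $\Tree(R)$ lie on an $n$-dimensional Lipschitz graph $\Gamma_R$.
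\item[(c)] $\displaystyle\sum_{Q\in\Tree(R)}\beta_\mu(2B_Q)^2\,\mu(Q)\lesssim\theta(R)\,\mu(R)$.
\end{itemize}
\end{lemma}

\begin{proof}
We normalize so that $\theta(R)=1$, $\ell(R)=\frac1{20}$, $L_R=\R^n\times\{0\}$ and $\pi z_R=0$, where $\pi$ is the orthogonal projection onto $\R^n$. Then $\mu(R)\approx1$. We will choose first $s$, then a large integer $q$, and finally $\delta$ and $N$. The implicit constants depend on none of these.

Let $\TT=\Tree(R)\cup\HD\cup\BA$. Every $Q\in\TT$ is good and has $1-s\leq\theta(Q)\lesssim1$. By induction and Lemma \ref{lemflat}(c), the cubes of $\TT$ are flat, and each of them other than $R$ is a successor of a cube of $\Tree(R)$ of comparable size. By Lemma \ref{lemflat}(b), their planes make angles of at most $2\eta$ with $L_R$. So, for $Q\in\TT$, the plane $L_Q$ is the graph of a $3\eta$-Lipschitz affine map $a_Q:\R^n\to\R^{d-n}$. Since no cube of $\TT$ satisfies the condition defining $\BE$, we also have
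\begin{equation}\label{eqen}
\sum_{Q\in\TT}e(Q)\,\mu(Q)=\int_R\,\sum_{Q\in\TT:\,x\in Q}e(Q)\,d\mu(x)\lesssim\delta.
\end{equation}

\medskip\noindent{\em Step 1: the graph.}
Let $V_Q=B_n(\pi z_Q,K\ell(Q))$, where $K=K(n,d)$ is large compared with the implicit constants in Step 2, which do not depend on it. We claim that there is $\zeta=o(1)$ such that
\begin{equation}\label{eqcone}
|a_Q(u)-a_P(v)|\leq4\eta|u-v|+\zeta\,(\ell(Q)+\ell(P))\quad\mbox{for $P,Q\in\TT$, $u\in V_Q$, $v\in V_P$.}
\end{equation}
Let $r=|u-v|+|a_Q(u)-a_P(v)|+\ell(Q)+\ell(P)$. There are cubes $Q'\supset Q$ and $P'\supset P$ in $\TT$ with $\ell(Q')\approx\ell(P')\approx r$ and $|z_{Q'}-z_{P'}|\lesssim r$, with constants depending on $K$. Applying Lemma \ref{lemflat}(b) along the chain of successors from $Q'$ to $Q$ and summing a geometric series, we get $|a_Q(u)-a_{Q'}(u)|\leq o(1)r$. In the same way $|a_P(v)-a_{P'}(v)|\leq o(1)r$, and also $|a_{P'}(v)-a_{Q'}(v)|\leq o(1)r$. Thus $|a_Q(u)-a_P(v)|\leq3\eta|u-v|+o(1)r$, which implies \eqref{eqcone}.

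Define $A:\R^n\to\R^{d-n}$, one coordinate at a time, by
$$A^i(w)=\inf\bigl\{a_Q^i(u)+4\eta|w-u|+\zeta\,\ell(Q):\ Q\in\TT,\ u\in V_Q\bigr\}.$$
By \eqref{eqcone},
\begin{equation}\label{eqclose}
|A-a_Q|\leq o(1)\,\ell(Q)\quad\mbox{on $V_Q$, for all $Q\in\TT$.}
\end{equation}
Each $A^i$ is $4\eta$-Lipschitz, so $|\nabla A|\leq\eta_0$. Let $g(u)=(u,A(u))$ and $\Gamma_R=g(\R^n)$. If $y\in Q\in\TT$, then $|y-g(\pi y)|\leq2\ell(Q)$. This proves (b).

\medskip\noindent{\em Step 2: reduction to the setting of Section \ref{secgraph}.}
Let $\TT_0$ be the finite family of cubes of $\TT$ with side length at least $\ell_0$, where $0<\ell_0<\ell(R)$. All estimates will be uniform in $\ell_0$. Put $\kappa=4^{-q}$, $B_0=B(0,10d)$, and
$$h(y)=\min_{Q\in\TT_0}\bigl(|y-z_Q|+\ell(Q)\bigr),\qquad\rho(y)=\kappa\,h(y)+|y-g(\pi y)|,\qquad\nu=\mu|_{B_0}.$$
Note that $h\lesssim1$ on $2B_0$. Taking a suitable ancestor of the cube that attains the minimum, we see that
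\begin{equation}\label{eqnear}
\mbox{if $h(y)\lesssim r\lesssim1$, there is $Q\in\TT$ with $\ell(Q)\approx r$ and $|y-z_Q|\lesssim r$.}
\end{equation}

Lemma \ref{lemflat}(a) for $R$ gives $\|\nu\|\lesssim1$. If $y\in2B_0$ and $\kappa h(y)\leq r\leq1$, we apply the same lemma to the cube given by \eqref{eqnear} at the scale $\max(r,h(y))\leq r/\kappa$. We get $\mu(B(y,r))\lesssim r^n+o(1)(r/\kappa)^n\lesssim r^n$. Hence \eqref{eqset} holds with $C_1$ depending only on $n$ and $d$. It is essential that $C_1$ does not depend on $q$.

For $u\in I_0$, let $m(u)$ be the least $k\geq0$ such that $h\circ g>r_k$ on the whole cube of $\II_k$ containing $u$. This is a bounded stopping time, and $2^{-m(u)}\approx h(g(u))$. In particular, $\rho(g(u))=\kappa h(g(u))\leq2^{-m(u)-q}$ if $q$ is large. We use the notation $\vt_k$, $X_k$, $S$ from Section \ref{secgraph}.

Let $u\in I_0$ and $k\leq m(u)$. By \eqref{eqnear}, there is $Q\in\TT$ with $\ell(Q)\approx r_k$ and $|u-\pi z_Q|\lesssim r_k$. For any such $Q$,
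\begin{equation}\label{eqread}
\vt_k(u)=\theta(Q)+o(1),\qquad X_k(u)=\nabla a_Q+o(1).
\end{equation}
The first identity follows from \eqref{eqclose} and Lemma \ref{lemflat}(a). The second follows from \eqref{eqclose} and the divergence theorem on the cube of $\II_k$ containing $u$. In particular $\vt_0=1+o(1)$ on $I_0$.

Conversely, suppose that $y\in P\in\TT_0$ and $|u-\pi y|<\rho(y)$. Since $\rho(y)\leq4\ell(P)$, we have $u\in I_0$ and $h(g(u))\lesssim\ell(P)$. Therefore,
\begin{equation}\label{eqback}
\mbox{\eqref{eqread} holds with $Q=P$ for some $k\leq m(u)$.}
\end{equation}

\medskip\noindent{\em Step 3: the cubes from $\BA$.}
The dyadic cubes at which $m$ stops form a partition of $I_0$. Given such a cube $I\in\II_k$, take $Q$ as in \eqref{eqread} and set $I^*=\{(u,w):u\in I,\ |w-a_Q(u)|<r_k\}$. Approximating $\chi_{I^*}$ by Lipschitz functions, we obtain from Lemma \ref{lemflat}(a) that
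$$\mu(I^*)=\bigl(\theta(Q)J(\nabla a_Q)+o(1)\bigr)|I|\geq\int_I\bigl((1-s)J(X_m)-o(1)\bigr)\,du.$$
The sets $I^*$ are disjoint and, by \eqref{eqclose}, contained in $\{(u,w):u\in I_0,\ |w|<2\}$. This set has measure $1+o(1)$, by the same argument applied to $R$. So $\int_{I_0}J(X_m)\leq1+2s$, and then $\int_{I_0}|X_m|^2\leq8s$. By Doob's inequality, the set
$$V=\bigl\{u\in I_0:\ \max_{k\leq m(u)}|X_k(u)|\geq\eta/2\bigr\}$$
has $|V|\leq32s/\eta^2$. If $y\in P\in\BA\cap\TT_0$, then $|\nabla a_P|\geq\eta$, and \eqref{eqback} shows that $B_n(\pi y,\rho(y))\subset V$. Using Lemma \ref{lemtrans} and letting $\ell_0\to0$, we get $\mu(\BA)\lesssim s/\eta^2$. We now fix $s$ so that
\begin{equation}\label{eqBA}
\mu(\BA)\leq\tfrac12\,\mu(R).
\end{equation}

\medskip\noindent{\em Step 4: the cubes from $\HD$.}
For $u\in I_0$, let $B^u=B(g(u),\kappa h(g(u)))$. By \eqref{eqclose} and Lemma \ref{lemflat}(a), applied to a cube $Q$ as in \eqref{eqread} with $k=m(u)$,
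\begin{equation}\label{eqBu}
\mu(E\cap B^u)\gtrsim\bigl(\kappa h(g(u))\bigr)^n.
\end{equation}
Let $x\in B^u$ and $k\leq m(u)+q$. Then $h(x)\approx h(g(u))$ and $r_k\gtrsim2^q\kappa h(x)$. The growth condition in \eqref{eqset} gives $|\vt_k(u)-\vphi_{r_k}*\mu(x)|\lesssim\kappa h(x)/r_k$. So, by \eqref{eqker},
$$S(u)^2\lesssim4^{-q}+\int_{\kappa h(x)}^1\Delta_\mu(x,r)^2\,\frac{dr}r.$$
We average this over $x\in E\cap B^u$ with respect to $\mu$ and integrate in $u$. For fixed $x$, the set of $u$ with $x\in B^u$ has measure $\lesssim(\kappa h(x))^n$. Thus, by \eqref{eqBu},
$$\|S\|_{L^2(I_0)}^2\lesssim4^{-q}+\int_{E\cap B_0}\int_{\kappa h(x)}^1\Delta_\mu(x,r)^2\,\frac{dr}r\,d\mu(x).$$
If $\delta\ll\kappa$, then \eqref{eqnear} shows that each pair $(x,r)$ in this integral lies in the domain of the integral defining $e(Q)$ for some $Q\in\TT$. By \eqref{eqen}, $\|S\|^2_{L^2(I_0)}\lesssim4^{-q}+\delta$. Proposition \ref{propograph} now yields
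$$\int_{I_0}\max_{k\leq m}(\vt_k-\vt_0)\,du\lesssim q^{-1/2}+q^{1/2}2^{-q}\lesssim q^{-1/2}.$$
If $y\in P\in\HD\cap\TT_0$, then by \eqref{eqback} the integrand is at least $s/4$ on $B_n(\pi y,\rho(y))$. Using Lemma \ref{lemtrans} and letting $\ell_0\to0$, we conclude that
\begin{equation}\label{eqHD}
\mu(\HD)\lesssim s^{-1}q^{-1/2}\mu(R).
\end{equation}

\medskip\noindent{\em Step 5: proof of {\rm (a)}.}
Every $P\in\Stop(R)$ is a successor of some $Q\in\Tree(R)$, and $\theta(Q)\leq2$. So $\Phi(P)\lesssim\mu(P)$ by \eqref{eqdecay}. If $P$ is not flat, Lemma \ref{lemflat}(c) with $c=\frac14\Lambda^{-1/2}$ shows that $\Lambda\theta(P)^2\leq\frac14$. Hence $\Phi(P)\leq(1-s)^2\mu(P)$ for all $P\in\LD$, flat or not. For $P\in\BA$ we have $\Phi(P)\leq(1+\frac s2)^2\mu(P)$. By \eqref{eqBA},
$$\sum_{P\in\LD\cup\BA}\Phi(P)\leq\frac{(1-s)^2+(1+\frac s2)^2}2\,\mu(R)\leq\Bigl(1-\frac s3\Bigr)\Phi(R).$$
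By \eqref{eqHD}, we can fix $q$ so that the cubes from $\HD$ contribute at most $\frac s{12}\Phi(R)$. Finally, the definition of $\BE$ gives $\delta\,\mu(\BE)\leq\sum_{Q\in\Tree(R)\cup\Stop(R)}e(Q)\mu(Q)$, and (a) follows.

\medskip\noindent{\em Step 6: proof of {\rm (c)}.}
Let $Q\in\TT_0$ and $y\in2B_Q$, so that $\rho(y)\lesssim\ell(Q)$. If $a$ is affine and $|v-\pi y|<\rho(y)$, the distance from $y$ to the graph of $a$ is at most $C\rho(y)+|A(v)-a(v)|$. By Lemma \ref{lemtrans},
$$\beta_\mu(2B_Q)^2\mu(Q)\lesssim\int_{2B_Q}\frac{\rho^2}{\ell(Q)^2}\,d\nu+\inf_a\int_{B_n(\pi z_Q,C\ell(Q))}\frac{|A-a|^2}{\ell(Q)^2}\,dv.$$
In each generation the balls $2B_Q$ have bounded overlap. So do the balls $B_n(\pi z_Q,C\ell(Q))$, because $\dist(z_Q,\Gamma_R)\lesssim\ell(Q)$. Summing a geometric series, we see that the first terms add up to at most $C\|\nu\|$. The second terms add up to at most $C$, by Dorronsoro's Carleson estimate for the affine approximation of Lipschitz functions \cite{Do}. Letting $\ell_0\to0$ gives (c).
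\end{proof}

\section{Finiteness of the square function implies the existence of density}

We fix $N$ so that Lemma \ref{lemmain} holds for all small $\delta$, and then $\delta$ so that Lemma \ref{lemnonflat} holds too. Both depend only on $n$ and $d$. Theorem \ref{teomain} will be deduced from the following result. With $E=\R^d$, it also gives the inequality $\gtrsim$ in Theorem \ref{teol2}.

\begin{theorem}\label{teoloc}
Let $\mu$ be a compactly supported Radon measure and $E$ a Borel set with $\int_E(T\mu)^2d\mu<\infty$. There is a Borel set $U$ such that
$$\mu(U)\lesssim\mu(\R^d\setminus E),\qquad\int_{\R^d\setminus U}\bigl((M\mu)^2+W\mu\bigr)\,d\mu\lesssim\int_E(T\mu)^2\,d\mu,$$
and $\Theta^n(x,\mu)$ exists and is finite for $\mu$-a.e.\ $x\notin U$.
\end{theorem}

\begin{proof}
If $\mu(E)=0$, take $U=\R^d$. Otherwise $\int_E(T\mu)^2d\mu>0$, because $T\mu>0$ everywhere. Since $\theta(R_0)\approx\|\mu\|/\ell(R_0)^n$, we can start the lattice at a scale so large that $\Phi(R_0)\leq\int_E(T\mu)^2d\mu$.

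We define $\Stop(R)$ for every doubling cube $R$, using the first of these rules that applies.
\begin{itemize}
\item[(1)] If $R$ is terminal, $\Stop(R)$ is empty.
\item[(2)] If $e(R)>\delta\,\theta(R)^2$, then $\Stop(R)$ consists of the successors of $R$.
\item[(3)] If $R$ is not flat, $\Stop(R)$ is the family $\mathcal S_j(R)$ from Lemma \ref{lemnonflat}.
\item[(4)] Otherwise, $\Stop(R)$ is the family from Section \ref{sectree}.
\end{itemize}
In cases (2)--(4), let $\Tree(R)$ be the family of doubling cubes in $R$ not contained in any cube of $\Stop(R)$. In all three cases $\theta(Q)\lesssim\theta(R)$ for $Q\in\Tree(R)$, and
\begin{equation}\label{eqstep}
\sum_{P\in\Stop(R)}\Phi(P)\leq\Bigl(1-\frac s4\Bigr)\Phi(R)+C\sum_{Q\in\Tree(R)\cup\Stop(R)}e(Q)\,\mu(Q).
\end{equation}
Indeed, in case (2) the left side is $\lesssim\theta(R)^2\mu(R)\lesssim e(R)\mu(R)$ by \eqref{eqdecay}. The other cases are \eqref{eqnonflat} and Lemma \ref{lemmain}(a).

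Let $\Top_0=\{R_0\}$ and $\Top_{j+1}=\bigcup_{R\in\Top_j}\Stop(R)$. Let $U$ be the union of the terminal cubes in $\bigcup_j\Top_j$, and let $\Top$ be the family of the non-terminal ones. The terminal ones are disjoint, so $\mu(U)\leq2\mu(\R^d\setminus E')\lesssim\mu(\R^d\setminus E)$ by \eqref{eqE}.

A cube belongs to $\Tree(R)\cup\Stop(R)$ for at most two $R\in\Top$. Also, a pair $(x,r)$ appears in the definition of $e(Q)$ for a bounded number of cubes $Q$. Hence, iterating \eqref{eqstep} and summing the resulting geometric series, we obtain
\begin{equation}\label{eqpack}
\sum_{R\in\Top}\theta(R)^2\mu(R)\leq\sum_{R\in\Top}\Phi(R)\lesssim\Phi(R_0)+\sum_Qe(Q)\mu(Q)\lesssim\int_E(T\mu)^2\,d\mu.
\end{equation}

Let $x\in\supp\mu\setminus U$. Every doubling cube containing $x$ belongs to $\Tree(R)$ for some $R\in\Top$. If $x\in Q\in\DD_k$, $A_0^{-k-1}<r\leq A_0^{-k}$ and $\wh Q\in\Tree(R)$, then by \eqref{eqdecay}
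\begin{equation}\label{eqpt}
\Theta_\mu(x,r)\lesssim D(Q)\lesssim\frac{\ell(Q)}{\ell(\wh Q)}\,\theta(R).
\end{equation}
The radii $r>A_0^{-k_0}$ contribute at most $C\theta(R_0)^2$ to $M\mu(x)^2$ and to $W\mu(x)$. Thus $M\mu(x)^2\lesssim\sum_{R\in\Top}\theta(R)^2\chi_R(x)$, and \eqref{eqpack} gives the required bound for $M\mu$.

We turn to $W\mu$. The radii in \eqref{eqpt} contribute to $W\mu(x)$ at most a constant times
$$w(Q)=D(Q)\min\bigl(D(Q),\beta_\mu(B_Q)^2\bigr).$$
By \eqref{eqpack}, it suffices to check that, for each $R\in\Top$,
$$\sum_{Q\in\DD:\,\wh Q\in\Tree(R)}w(Q)\,\mu(Q)\lesssim\theta(R)^2\mu(R).$$
In cases (2) and (3) this follows from \eqref{eqpt}, since $\Tree(R)$ spans a bounded number of generations. In case (4), consider first the cubes $Q$ in the sum that contain a cube of $\Tree(R)$. They satisfy $\ell(Q)\approx\ell(\wh Q)$, because consecutive cubes of $\Tree(R)$ have comparable sizes. So $w(Q)\lesssim\theta(R)\beta_\mu(2B_{\wh Q})^2$, and Lemma \ref{lemmain}(c) applies. Among the other cubes $Q$, those containing a given point all have the same $\wh Q$, namely the smallest cube of $\Tree(R)$ that contains the point. By \eqref{eqpt}, their contribution is $\lesssim\theta(R)^2\mu(R)$ as well.

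It remains to consider the density. By \eqref{eqpack}, $\sum_{R\in\Top}\theta(R)^2\chi_R(x)<\infty$ for $\mu$-a.e.\ $x$. Take such a point $x\in\supp\mu\setminus U$. Then $M\mu(x)<\infty$, and we may suppose that $\Theta^{n,*}(x,\mu)>0$. Apply \eqref{eqpt} along a sequence $r\to0$ on which $\Theta_\mu(x,r)$ is bounded below. Then $\ell(\wh Q)\to0$, while $\theta(R)$ is bounded below, so that only finitely many cubes $R$ occur. Hence $x$ belongs to infinitely many cubes of a single $\Tree(R)$. This can only happen in case (4), and so $x\in\Gamma_R$.

By the differentiation theorem for Radon measures and the density theorem for rectifiable sets \cite[Theorems 2.12 and 16.2]{Ma}, $\Theta^n(x,\mu)$ exists for $\HH^n$-a.e.\ $x\in\Gamma_R$. The restriction of $\mu$ to $\{M\mu<\infty\}$ is absolutely continuous with respect to $\HH^n$, and there are countably many graphs $\Gamma_R$. The last assertion follows.
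\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{teomain}]
Let $F$ be the set where \eqref{eqsq} fails, and $Z$ the set where $\mu$ does not have a finite density. If $B$ is a ball, then $T(\mu|_B)<\infty$ on $B\setminus F$. We apply Theorem \ref{teoloc} to $\mu|_B$ and $E=\{T(\mu|_B)\leq\lambda\}$, and let $\lambda\to\infty$. This gives
$$\mu(B\cap Z)\lesssim\mu(B\cap F)\quad\mbox{for every ball $B$.}$$
By the differentiation theorem, $\chi_Z\lesssim\chi_F$ $\mu$-a.e. So $\mu(Z\setminus F)=0$, which is the last statement of the theorem. Together with Preiss' theorem, it gives (b)$\Rightarrow$(a). An $n$-rectifiable measure has positive and finite density almost everywhere, so (a)$\Rightarrow$(b) is contained in \cite[Theorem 1.1]{TT}.
\end{proof}

\section{$T\mu$ is controlled by $M\mu$ and $W\mu$}

In this section we prove the remaining inequality of Theorem \ref{teol2}. We use two known results. The first one \cite[Theorem 1.1]{CGLT} asserts that every uniformly $n$-rectifiable measure $\sigma$ satisfies
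\begin{equation}\label{eqcglt}
\int_{B(x_0,t)}\int_0^t\Delta_\sigma(x,r)^2\,\frac{dr}r\,d\sigma(x)\leq Ct^n\quad\mbox{for $x_0\in\supp\sigma$, $t>0$,}
\end{equation}
with $C$ depending on the uniform rectifiability constants. It applies to bi-Lipschitz images of Lebesgue measure in $\R^n$. The second is the corona decomposition of Azzam and Tolsa \cite{AT}, which we take from \cite[Lemma D]{Gi}.

\begin{theorem}\label{teoat}
Let $\mu$ be compactly supported, with $M\mu\leq1$ everywhere. There is a family $\mathcal F$ of doubling cubes containing $R_0$ such that
$$\sum_{R\in\mathcal F}\theta(R)^2\mu(R)\lesssim\|\mu\|+\int W\mu\,d\mu.$$
For each $R\in\mathcal F$ there is a $C$-bi-Lipschitz map $g:\R^n\to\R^d$ with the following properties, where $\mathcal S(R)$ is the family of maximal cubes of $\mathcal F$ strictly contained in $R$.
\begin{itemize}
\item[(a)] $\mu$-almost all of $R\setminus\bigcup_{Q\in\mathcal S(R)}Q$ lies in $g(\R^n)$.
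\item[(b)] For each $Q\in\mathcal S(R)$ there is a cube $\wt Q$, with $Q\subset\wt Q\subset R$, such that $28B(\wt Q)$ meets $g(\R^n)$ and $\int_{56B(\wt Q)\setminus Q}|y-z_Q|^{-n}d\mu(y)\lesssim\theta(R)$.
\item[(c)] If $Q\subset R$ is not contained in a cube of $\mathcal S(R)$, then $\Theta_\mu(30B(Q))\lesssim\theta(R)$.
\end{itemize}
\end{theorem}

\begin{lemma}\label{lemgrowth}
If $\mu$ is compactly supported and $M\mu\leq1$ everywhere, then $\int(T\mu)^2d\mu\lesssim\|\mu\|+\int W\mu\,d\mu$.
\end{lemma}

\begin{proof}
For $Q\in\DD_k$ write $t_Q=\frac12A_0^{-k}$. Fix $R\in\mathcal F$. For $x\in Q\in\mathcal S(R)$, put $a(x)=t_Q$ and $b(x)=t_{\wt Q}$. On the rest of $R$ put $a=b=0$, and discard the null set in (a). The radii $r\geq t_{R_0}$ contribute at most $C$ to $T\mu(x)^2$. So it is enough to show that
\begin{equation}\label{eqone}
\int_R\int_{a(x)}^{t_R}\Delta_\mu(x,r)^2\,\frac{dr}r\,d\mu(x)\lesssim\theta(R)^2\mu(R).
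\end{equation}
We normalize so that $\ell(R)=\theta(R)=1$. In \eqref{eqone} we may replace $\mu$ by $\nu=\mu|_{30B(R)}$. By (c), $\Theta_\nu(x,r)\lesssim1$ for $x\in R$ and $r\geq a(x)$. Using also (b) and Fubini, we get
$$\int_{a(x)}^{b(x)}\Delta_\nu(x,r)^2\,\frac{dr}r\lesssim\int_{a(x)}^{2b(x)}\Theta_\nu(x,r)\,\frac{dr}r\lesssim1.$$

For the remaining radii, let $\pi:\R^d\to\R^n$ be a Lipschitz extension of $g^{-1}$, and set $\rho(y)=\ve+\inf_{x\in R}(|x-y|+b(x))$, with $\ve>0$. Since $|y-g(\pi y)|\lesssim\dist(y,g(\R^n))\lesssim\rho(y)$, the conditions \eqref{eqset} hold. The functions $f_k$ are bounded and supported in a fixed ball of radius $C$. So Lemma \ref{lemcomp} and \eqref{eqcglt} imply that
$$F(u):=\sum_{k\geq0:\,r_k\geq\rho(g(u))}|\psi_{r_k}*\nu(g(u))|^2\quad\mbox{satisfies}\quad\int F\,du\lesssim1.$$
If $x\in R$ and $|u-\pi x|<\rho(x)$, then $|g(u)-x|+\rho(g(u))\leq C\rho(x)$. For $r_k\geq C\rho(x)$ we thus have $|\psi_{r_k}*\nu(x)-\psi_{r_k}*\nu(g(u))|\lesssim(\rho(x)/r_k)^{1/2}$. Hence
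$$\int_{\rho(x)}^\infty\Delta_\nu(x,r)^2\,\frac{dr}r\lesssim1+F(u).$$
By Lemma \ref{lemtrans}, the integral of the left side over $R$ with respect to $\nu$ is $\lesssim1$. As $\rho\leq b+\ve$ on $R$, letting $\ve\to0$ gives \eqref{eqone}.
\end{proof}

Next we allow the growth condition to fail at small scales.

\begin{lemma}\label{lemtrunc}
Let $\mu$ be compactly supported and let $\rho:\R^d\to[0,\infty)$ be $1$-Lipschitz. Suppose that $\Theta_\mu(x,r)\leq1$ whenever $r\geq\rho(x)$. Then
$$\iint_{r>\rho(x)}\Delta_\mu(x,r)^2\,\frac{dr}r\,d\mu(x)\lesssim\|\mu\|+\iint_{r>\rho(x)}\beta_\mu(x,r)^2\,\Theta_\mu(x,r)\,\frac{dr}r\,d\mu(x).$$
\end{lemma}

\begin{proof}
Let $\lambda$ be normalized Lebesgue measure on the unit ball of $\R^d$. Let $\wt\mu$ be the image of $\mu\times\lambda$ under $(x,w)\mapsto\wt x=x+\frac1{10}\rho(x)w$. For $r\geq\rho(x)$ we have $\wt\mu(B(x,r))\leq\mu(B(x,2r))$. For $r<\rho(x)$ we have $\wt\mu(B(x,r))\lesssim\rho(x)^n(r/\rho(x))^d$, and so $\Theta_{\wt\mu}(x,r)\lesssim r/\rho(x)$. In particular $M\wt\mu\lesssim1$.

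For $r>\rho(x)$ put
$$\mathcal E(x,r)=\Bigl(\frac{\rho(x)}r\Bigr)^{1/2}+\frac1{r^n}\int_{B(x,2r)}\Bigl(\frac{\rho(y)}r\Bigr)^{1/2}d\mu(y).$$
In this integral $\rho(y)\leq3r$. So $\mathcal E\lesssim1$, and Fubini gives $\iint_{r>\rho(x)}\mathcal E\,\frac{dr}r\,d\mu\lesssim\|\mu\|$. Each point $y$ is moved by at most $\rho(y)/10$. Therefore, for $r>\rho(x)$,
\begin{align*}
|\psi_r*\mu(x)-\psi_r*\wt\mu(\wt x)|&\lesssim\mathcal E(x,r),\\
\beta_{\wt\mu}(\wt x,r)^2\,\Theta_{\wt\mu}(\wt x,r)&\lesssim\beta_\mu(x,2r)^2\,\Theta_\mu(x,2r)+\mathcal E(x,r).
\end{align*}
For $r\leq\rho(x)$ we have $\beta_{\wt\mu}(\wt x,r)^2\,\Theta_{\wt\mu}(\wt x,r)\lesssim(r/\rho(x))^2$. By the first estimate and \eqref{eqker}, the left side in the lemma is $\lesssim\|\mu\|+\int(T\wt\mu)^2d\wt\mu$. By the other two, $\int W\wt\mu\,d\wt\mu$ is bounded by a constant times the right side. Lemma \ref{lemgrowth}, applied to a multiple of $\wt\mu$, completes the proof.
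\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{teol2}]
Only the inequality $\lesssim$ remains, and we may assume that $M\mu\in L^2(\mu)$. For $j\in\Z$ let
$$\rho_j(x)=\inf\bigl\{|x-y|+t:\ y\in\R^d,\ t>0,\ \Theta_\mu(y,r)\leq2^j\mbox{ for all }r\geq t\bigr\}.$$
These functions are $1$-Lipschitz and non-increasing in $j$. We have $\Theta_\mu(x,r)\leq3^n2^j$ for $r\geq\rho_j(x)$, and $\rho_j(x)=0$ if $M\mu(x)\leq2^j$. So, for $\mu$-a.e.\ $x$, $\rho_j(x)$ vanishes for large $j$ and tends to $\infty$ as $j\to-\infty$. For these points, the intervals
$$G_j(x)=\bigl(\tfrac1{100}\rho_{j+1}(x),\,\tfrac1{100}\rho_j(x)\bigr],\qquad j\in\Z,$$
form a partition of $(0,\infty)$.

Cover $\{\rho_j>0\}$ by Whitney balls $B=B(x_B,\frac1{10}\rho_j(x_B))$ such that the balls $2B$ have bounded overlap. Then $2B\subset\{M\mu>2^j\}$ and $\Theta_\mu(2B)\lesssim2^j$. If $x\in B$ and $r\in G_j(x)$, then $B(x,2r)\subset2B$. We apply Lemma \ref{lemtrunc} to $c\,2^{-j}\mu|_{2B}$ with $\rho=\frac1{100}\rho_{j+1}$. On its right side, for $r>\frac1{100}\rho_j(x)$, we use the trivial bound $\beta_{\mu|_{2B}}^2\Theta_{\mu|_{2B}}\leq(\mu(2B)/r^n)^2$. The result is
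$$\int_B\int_{G_j(x)}\Delta_\mu(x,r)^2\,\frac{dr}r\,d\mu\lesssim2^{2j}\mu(2B)+\int_{2B}\int_{G_j(x)}\beta_\mu(x,r)^2\,\Theta_\mu(x,r)\,\frac{dr}r\,d\mu.$$
Now sum over $B$ and $j$, and use that $\sum_j2^{2j}\mu(\{M\mu>2^j\})\approx\int(M\mu)^2d\mu$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{corosio}]
If $Q$ is a Euclidean cube with side length $\ell$, then $M(\mu|_Q)\gtrsim\mu(Q)/\ell^n$ on $Q$. So, by Theorem \ref{teol2}, (i) is equivalent to
\begin{equation}\label{eqjones}
\sup_{x\in\R^d}M\mu(x)<\infty\quad\mbox{and}\quad\int_QW(\mu|_Q)\,d\mu\leq C\mu(Q)\quad\mbox{for all $Q$.}
\end{equation}
Girela-Sarri\'on \cite{Gi} proved that \eqref{eqjones} implies (ii), and Jaye, Nazarov and Tolsa proved the converse; see \cite[Theorems 1.2 and 1.3]{JNT}. Clearly (ii) includes the Riesz transform $\mathcal R$. Suppose finally that $d=n+1$ and that $\mathcal R$ is bounded in $L^2(\mu)$. Since $\mu$ has no atoms, $M\mu$ is bounded \cite[Part III, Proposition 1.4]{Da}. By D\k{a}browski and Tolsa \cite{DT}, every finite measure $\nu$ in $\R^{n+1}$ with $M\nu\leq1$ satisfies $\int W\nu\,d\nu\lesssim\|\mathcal R\nu\|_{L^2(\nu)}^2+\|\nu\|$. Applying this to a multiple of $\mu|_Q$ gives \eqref{eqjones}.
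\end{proof}

\end{document}
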